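# The fractional De Giorgi conjecture is false in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently small $s>0$ we construct a bounded solution of $(-\Delta)^su=u-u^3$ in $\mathbb R^8$ that is strictly increasing in one direction and is not one-dimensional. We also construct a global minimizer in $\mathbb R^7$ that is not one-dimensional.

## 1. Introduction

Consider the fractional Allen–Cahn equation
$$(-\Delta)^su=f(u):=u-u^3,\qquad |u|\le1\quad\text{in }\mathbb R^N.\tag{1}$$
The fractional De Giorgi conjecture asserts that, for $N\le8$, every solution with $\partial_Nu>0$ is one-dimensional, that is, a function of $x\cdot e$ for some $e$.

**Known results.** For $s=1$, Savin [S1] proved that global minimizers are one-dimensional for $N\le7$. He also proved the conjecture for $N\le 8$ when $u\to\pm1$ as $x_N\to\pm\infty$. Nonplanar monotone solutions exist for $N\ge9$ [dPKW], and nonplanar minimizers for $N\ge8$ [LWW].

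For $s<1$ the conjecture is known in these cases:

- $N=2$ [CSM, CS, SiV] and $N=3$ [CC, DFV];
- $N=4$ and $s=1/2$ [FS];
- $N\le8$ under the limit condition, if $s\ge1/2$ [S2] or $s$ is close to $1/2$ [DSV];
- $N\le8$ without that condition, if $s<1/2$ is close to $1/2$, by combining [CCS] and [DSTV].

A counterexample for $N\ge9$ and $s>1/2$ was announced in [CLW]. Stable saddle-shaped solutions exist in even dimensions $N\ge14$ [FNSP]. For $s<1/2$, to my knowledge, no nonplanar monotone solution or minimizer was known in any dimension.

Singular cones minimizing the fractional perimeter were found recently: the Simons cone in $\mathbb R^8$ [NP, X1], and, for small order, a Lawson cone in $\mathbb R^7$ (Palatucci [P]). The construction of nonplanar minimizers of (1) in $\mathbb R^7$ and of nonplanar monotone solutions in $\mathbb R^8$ are listed as open problems in [X2]. We solve both for small $s$.

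**Theorem 1.** There is $s_0>0$ such that the following hold for $0<s<s_0$.

(a) Equation (1) has a global minimizer in $\mathbb R^7$ that is not one-dimensional. Its blow-down is a Lawson cone.

(b) Equation (1) has a solution in $\mathbb R^8$ with $\partial_8u>0$ that is not one-dimensional. This solution is a global minimizer.

The number $s_0$ is not explicit, and we make no claim about the limits of $u$ as $x_8\to\pm\infty$.

**The geometric input.** Let $\sigma=2s<1$ and $n=p+q\ge5$, with $p,q\ge2$. Write $x=(x',x'')\in\mathbb R^p\times\mathbb R^q$ and $G=O(p)\times O(q)$. Put
$$K(x)=|x|^{-n-\sigma},\qquad \chi_E=1_E-1_{E^c},\qquad H[E](x)=-\,\mathrm{p.v.}\!\int\chi_E(y)K(x-y)\,dy.$$
Among the cones $\mathcal C_\tau=\{|x''|<\tau|x'|\}$, exactly one has $H=0$ [DPW, Theorem 3]. Call it $\mathcal C=\mathcal C_{\tau_0}$, and set $F=|x|^2(\tau_0^2|x'|^2-|x''|^2)$. Consider the following condition.

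**(P)** The cone $\mathcal C$ minimizes the $\sigma$-perimeter in every ball, and for some $c>0$,
$$\frac{H[\{F>F(x)\}](x)}{F(x)}\le-c\qquad\text{whenever }|x|=1,\ F(x)\ne0.$$

Palatucci proves (P) for $(p,q)=(4,3)$ and all small $\sigma$. Minimality is [P, Theorem 1.1]. The inequality is the positivity, on the whole closed meridian, of the continuous quotient in the proof of [P, Proposition 2.2]; the hypothesis of that proposition is verified in the rest of [P]. Theorem 1 therefore follows from the next result.

**Theorem 2.** Assume (P). Then (1) has a $G$-invariant global minimizer $v$ in $\mathbb R^n$ with $v(r\,\cdot)\to\chi_{\mathcal C}$ as $r\to\infty$. It also has a global minimizer in $\mathbb R^{n+1}$ that satisfies $\partial_{n+1}u>0$ and is not one-dimensional.

**Method.** The guiding idea is that of del Pino, Pacard and Wei [dPPW]; see also [dPKW]. A large dilation of a nonflat minimal hypersurface should carry a nonplanar solution. The displacement of the layer is governed by the Jacobi operator, which is controlled by homogeneous barriers.

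Their construction starts from a very accurate approximate solution. This is impractical for small $s$, where the layer has tails of size $r^{-2s}$. We instead apply the Jacobi barrier to the displacement *between two exact solutions*. The main device, in Section 5, is a family of deformations that can be made exactly isometric at any contact point. It requires no knowledge of the fine structure of the layer, and is related to Caffarelli's variable-radius sup-convolutions [C]. The passage from $\mathbb R^n$ to $\mathbb R^{n+1}$ follows the strategy of Jerison and Monneau [JM].

## 2. Standard facts

Let $W(u)=(1-u^2)^2/4$ and $Lu(x)=\int(u(x)-u(y))K(x-y)\,dy$. Until Section 7 we dilate so that (1) reads $Lu=f(u)$. A minimizer in $\Omega$ minimizes
$$\frac14\iint_{\mathbb R^{2n}\setminus(\Omega^c)^2}|u(x)-u(y)|^2K(x-y)+\int_\Omega W(u)$$
with fixed exterior data. A global minimizer does so in every ball.

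**(M1)** Minimizers exist in bounded Lipschitz domains for all exterior data with values in $[-1,1]$. Solutions satisfy uniform interior estimates of all orders. If $\Omega$ is convex, the difference of two solutions with the same exterior data is continuous in $\mathbb R^n$ [RS]. A solution minimizes in $\Omega$ if and only if
$$\tfrac12\langle L\phi,\phi\rangle+\int\big[W(u+\phi)-W(u)-W'(u)\phi\big]\ge0\tag{2}$$
for all bounded $\phi\in H^s$ vanishing outside $\Omega$. In particular, minimality passes to locally uniform limits.

**(M2)** Two minimizers with ordered exterior data are ordered, in the same direction as the data if these differ. Indeed, replacing $u,v$ by their maximum and minimum lowers the total energy by a positive multiple of $\iint(u-v)_+(x)(u-v)_-(y)K(x-y)$.

Consequently, a global minimizer is the unique minimizer in $\Omega$ with its own data. Another one would be ordered with it and would minimize in a larger ball. Subtracting the two equations at a point outside $\overline\Omega$ gives equality. The same statements hold for the $\sigma$-perimeter.

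**(M3)** [SV1, SV2] Let $u_j$ minimize in $B_{a_jr_j}$, where $r_j\to\infty$ and $a_j\to a\in(0,\infty]$. Along a subsequence, $u_j(r_j\,\cdot)\to\chi_E$ in $L^1_{\rm loc}(B_a)$ and locally uniformly in $B_a\setminus\partial E$. If $a=\infty$, then $E$ is a global minimizer of the $\sigma$-perimeter, possibly trivial. In particular, the constant $0$ is not a global minimizer.

**(M4)** [CRS, BFV] Let $E$ be a nontrivial global minimizer of the $\sigma$-perimeter.

- Its blow-ups at boundary points and its blow-downs are nontrivial minimizing cones. If a blow-up at $0$ equals a blow-down, then $E$ is a cone, by the monotonicity formula.
- We have $H[E]\le0$ at points with an exterior tangent ball, and $H[E]\ge0$ at points with an interior one.
- Convergence of minimizers in $L^1_{\rm loc}$ implies local Hausdorff convergence of their boundaries, and smooth convergence near regular points of the limit.

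We regard $G$-invariant functions as functions of $\bar x=(|x'|,|x''|)$. For points of the plane, write $z\preceq z'$ if $z_1\le z_1'$ and $z_2\ge z_2'$. A $G$-invariant function is *doubly monotone* if it is nondecreasing for $\preceq$. We put $A_r=B_{2r}\setminus B_r$.

## 3. Minimizing sets near the cone

Let $\nu$ be the inner normal of $\mathcal C$. The Jacobi operator is
$$J\phi(x)=\mathrm{p.v.}\!\int_{\partial\mathcal C}(\phi(y)-\phi(x))K(x-y)+\phi(x)\int_{\partial\mathcal C}(1-\nu(x)\cdot\nu(y))K(x-y).$$
Let $\Xi_\delta$ be a smooth family of diffeomorphisms with $\Xi_0=\mathrm{Id}$ and initial velocity $Z$, equal to the identity outside a compact subset of $\mathbb R^n\setminus\{0\}$. Put
$$K_\delta(x,y)=\det D\Xi_\delta(y)\,K(\Xi_\delta y-\Xi_\delta x).$$
For $x\in\partial\mathcal C\setminus\{0\}$, a change of variables and the first variation formula [DPW] give
$$H[\Xi_\delta\mathcal C](\Xi_\delta x)=-\,\mathrm{p.v.}\!\int\chi_{\mathcal C}(y)K_\delta(x,y)\,dy=2\delta\,J(Z\cdot\nu)(x)+o(\delta).\tag{3}$$

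Let $\eta_\Lambda$ be a cutoff in $r=|x|$, equal to $1$ on $[1/\Lambda,\Lambda]$ and compactly supported in $(0,\infty)$.

**Lemma 3.** Let $0<a<n-1$ and $m_j\to0$. Suppose that
$$|(E_j\triangle\mathcal C)\cap A_r|\le Cm_jr^{n-1}\max(r^{-a},r^{1+s})\qquad\text{for all }r>0.$$
Suppose also that on each compact annulus, for large $j$, $\partial E_j$ is a graph $\{x-h_j(|x|)\nu(x)\}$ over $\partial\mathcal C$, with $h_j=O(m_j)$ and each derivative of $h_j$ bounded uniformly in $j$. Then, uniformly on compact subsets of $\partial\mathcal C\setminus\{0\}$,
$$\lim_{\Lambda\to\infty}\limsup_{j\to\infty}\ m_j^{-1}\big|H[E_j](x-h_j\nu)+2J(\eta_\Lambda h_j)(x)\big|=0.$$

*Proof.* Replace $E_j$ by the set bounded by the graph of $\eta_\Lambda h_j$. Summing over dyadic annuli shows that this changes $H$ by $O(m_j(\Lambda^{a+1-n}+\Lambda^{-s}))$.

The new set is $(\mathrm{Id}+Z)\mathcal C$, where $Z$ extends $-\eta_\Lambda h_j\nu$. For $\Xi_\delta=\mathrm{Id}+\delta Z$, the kernel $\partial_\delta^2K_\delta$ is an even kernel in $y-x$ of size $\|Z\|_{C^2}^2K$, plus a remainder of size $\|Z\|_{C^2}^2\min(1,|y-x|)K$. Since $\partial\mathcal C$ is smooth near $x$, the Taylor remainder in (3) at $\delta=1$ is $O(\|Z\|^2_{C^2})$. By interpolation with the $C^5$ bound, this is $O(m_j^{6/5})$ for fixed $\Lambda$. ∎

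Put $b=(n-2-\sigma)/2$ and $\varkappa=(n+\sigma)/2$. For $\phi(r)=r^{-b}\tilde\phi(\log r)$, polar coordinates give $J\phi=r^{-b-1-\sigma}(\mathcal J\tilde\phi)(\log r)$, where
$$\mathcal J\tilde\phi(\ell)=\mathrm{p.v.}\!\int\big(\tilde\phi(\ell+\ell')-\tilde\phi(\ell)\big)k(\ell')\,d\ell'+\Psi_0\,\tilde\phi(\ell).\tag{4}$$
Here $\Psi_0$ is a constant and
$$k(\ell)=\int_\Sigma(2\cosh\ell-2\,\theta\cdot\theta')^{-\varkappa}d\theta',\qquad \Sigma=\partial\mathcal C\cap\partial B_1,\quad\theta\in\Sigma.$$
The kernel $k$ is even and comparable to $|\ell|^{-2-\sigma}$ near $0$. For $|\operatorname{Re}\zeta|<\varkappa$ we have $\mathcal Je^{\zeta\ell}=\Psi(\zeta)e^{\zeta\ell}$, with
$$\Psi(\zeta)=\Psi_0+\int(\cosh\zeta\ell-1)k(\ell)\,d\ell.$$

**Lemma 4.** There are exponents $0<\gamma_-<3<\gamma_+<n-1$ such that the following hold for every $\alpha\in(3,\gamma_+)$.

(i) $Jr^{-\alpha}<0$.

(ii) If $\phi(r)$ is continuous, $|\phi|\le\max(r^{-\alpha},r^{1+s})$, and $J\phi=0$ in distributions, then $\phi$ is a multiple of $r^{-\gamma_-}$.

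*Proof.* Apply Lemma 3 to $\{F>\mu\}$ as $\mu\downarrow0$, with $a=3$. Here $h=-\mu/|\nabla F|+O(\mu^2)$, and $|\nabla F|$ is a multiple of $r^3$ on $\partial\mathcal C$. Thus (P) gives $Jr^{-3}<0$, that is, $\Psi(b-3)<0$.

The function $\Psi$ is even and increasing on $[0,\varkappa)$, and $\Psi(b)>0$ because $J1>0$. So it has a zero $\zeta_0\in(|b-3|,b)$. Setting $\gamma_\pm=b\pm\zeta_0$ gives (i).

The generating function of the Gegenbauer polynomials gives
$$k(\ell)=\sum_{i\ge0}a_ie^{-\varkappa_i|\ell|},\qquad \varkappa_i=\varkappa+i,\qquad a_i=\frac1{|\Sigma|}\iint_{\Sigma\times\Sigma}C_i^{\varkappa}(\theta\cdot\theta').$$
We used that $G$ acts transitively on $\Sigma$. Since $\varkappa>(n-2)/2$, each $C_i^\varkappa$ is a nonnegative combination of the zonal harmonics $C_l^{(n-2)/2}$, and hence is a positive definite kernel. Thus $a_i\ge0$, and $a_0>0$. Integrating term by term,
$$\Psi(\zeta)=(\zeta^2-\zeta_0^2)\,\Theta(\zeta),\qquad \Theta(\zeta)=\sum_i\frac{2a_i\varkappa_i}{(\varkappa_i^2-\zeta_0^2)(\varkappa_i^2-\zeta^2)}.$$
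In the strip $|\operatorname{Re}\zeta|<\varkappa$ every term has nonnegative real part, and the first has positive real part. Hence $1/\Theta$ is holomorphic there, with polynomial growth on closed substrips.

Given $g\in C_c^\infty(\mathbb R)$, divide its two-sided Laplace transform by $\Theta$ and invert. By shifting the contour, the resulting function $g_1$ and all its derivatives are $O(e^{-\varkappa'|\ell|})$ for every $\varkappa'<\varkappa$. Moreover, $\mathcal Jg_1=g''-\zeta_0^2g$.

In (ii) we have $|\tilde\phi|\le e^{n|\ell|/2}$ and $n/2<\varkappa$, so $g_1$ is an admissible test function. It follows that $\tilde\phi''=\zeta_0^2\tilde\phi$, so $\phi$ is a combination of $r^{-\gamma_-}$ and $r^{-\gamma_+}$. The bound near $r=0$ excludes the second term. ∎

**Fix $\alpha\in(3,\gamma_+)$.** Let $\mathcal M$ be the class of nontrivial global minimizers $E$ of the $\sigma$-perimeter for which $\chi_E$ is doubly monotone.

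A cone in $\mathcal M$ is some $\mathcal C_\tau$, so it equals $\mathcal C$. By (M4), every $E\in\mathcal M$ therefore has two properties:

- If $0\in\partial E$, then $E=\mathcal C$.
- Outside a ball, $\partial E$ is a graph $\{x-h(|x|)\nu(x)\}$ over $\partial\mathcal C$, with $r^{i-1}h^{(i)}(r)\to0$ for all $i\ge0$.

With this convention, $h>0$ where $E$ is larger than $\mathcal C$.

**Lemma 5.** Let $E\in\mathcal M$.

(i) If $h\le Cr^{-\alpha}$ for large $r$, then $E\subset\mathcal C$. If $h\ge-Cr^{-\alpha}$ for large $r$, then $E\supset\mathcal C$.

(ii) In all cases, $E\subset\mathcal C$ or $E\supset\mathcal C$.

*Proof.* (i) Since $\alpha>3$, the first assumption gives $\liminf F\ge0$ at infinity in $E$. If $\inf_EF<0$, the infimum is attained at some $x\in\partial E$, because $\nabla F\neq0$ away from $0$. Then $E\subset\{F\ge F(x)\}$, so (M4) and (P) give
$$0\ge H[E](x)\ge H[\{F>F(x)\}](x)>0,$$
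a contradiction. The second statement is symmetric.

(ii) If $h=O(r^{-\alpha})$, use (i). Otherwise let $h$ be defined for $r\ge r_0$, and put
$$\varpi(r)=\max(r^{-\alpha},r^{1+s}),\qquad m(r)=\max_{r'\ge r_0}\frac{|h(r')|}{\varpi(r'/r)}.$$
As $r\to\infty$ we have $m(r)=o(r)$ and $r^\alpha m(r)\to\infty$. In particular, a maximizing radius $r^*=r^*(r)$ tends to infinity.

For any $r_j\to\infty$, Lemma 3 applies to $E/r_j$, with $a=\alpha$ and $m_j=m(r_j)/r_j$. Hence $\phi_j=h(r_j\,\cdot)/m(r_j)$ satisfies $|\phi_j|\le\varpi$, and $J(\eta_\Lambda\phi_j)$ is bounded on any given compact interval when $\Lambda$ is large. Caccioppoli's inequality for (4) bounds $\phi_j$ in $H^{(1+\sigma)/2}_{\rm loc}\subset C^{\sigma/2}_{\rm loc}$. By Lemmas 3 and 4, a subsequence converges locally uniformly to $Ar^{-\gamma_-}$, with $|A|\le1$.

Since $\varpi$ is submultiplicative, $m(r^*)=|h(r^*)|$. Applying the preceding paragraph to the radii $r^*$ gives
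$$|h(tr^*)|/|h(r^*)|\to t^{-\gamma_-}\qquad\text{locally uniformly in }t>0.\tag{5}$$
If $r^*\ge2r$ and $r$ is large, the radius $r^*/2$ therefore gives a larger value than $r^*$ in the definition of $m(r)$. If $r^*\le r/2$, so does $2r^*$, because $\alpha>\gamma_-$. Hence $r/2<r^*<2r$, and (5) shows that $h(r)\ne0$ for all large $r$. So $h$ eventually has one sign, and (i) applies. ∎

## 4. A pair of minimizers with the same data

Let $\mathcal S(R,\tau)$ be the set of minimizers in the convex domain
$$\Omega_{R,\tau}=\{|x'|<R,\ |x''|<\tau R\}$$
with exterior data $\chi_{\mathcal C_\tau}$.

**Lemma 6.** (i) Every $u\in\mathcal S(R,\tau)$ is doubly monotone.

(ii) Let $u_j\in\mathcal S(R_j,\tau_j)$, with $R_j\to\infty$ and $\tau_j\to\tau\in(0,\infty)$. If $\tau>\tau_0$, then $u_j(0)\to1$. If $\tau<\tau_0$, then $u_j(0)\to-1$. If $\tau=\tau_0$, then $u_j(R_j\,\cdot)\to\chi_{\mathcal C}$ in $L^1_{\rm loc}(\mathbb R^n)$.

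*Proof.* (i) For $g\in G$, the functions $u$ and $u\circ g$ are ordered by (M2) and have the same integral over the domain. So they coincide.

We now use polarization. Let $x\mapsto\hat x$ be the reflection across $\{x''_1=a\}$, where $a>0$, and let $\Pi=\{x''_1<a\}$. Replace $u(x)$ by $\max(u(x),u(\hat x))$ on $\Pi$ and by the minimum off $\Pi$. This preserves the exterior data. Writing $d(x)=u(x)-u(\hat x)$, it lowers the energy by a positive multiple of
$$\iint_{\Pi\times\Pi}d_+(x)\,d_-(y)\,\big(K(x-y)-K(x-\hat y)\big).$$
The exterior data give $d_+\not\equiv0$ on $\Pi$, so $d\ge0$ on $\Pi$. Thus $u$ is nonincreasing in $|x''|$. The same argument applies to $-u$ and $x'$.

(ii) After the change of variables $(x',x'')\mapsto(R_jx',R_j\tau_j\tau^{-1}x'')$, all the problems have domain $\Omega_{1,\tau}$ and data $\chi_{\mathcal C_\tau}$. The kernels are $(1+o(1))K$, and the coefficient of $W$ tends to infinity. Comparison with functions $\chi_{E'}$ gives an $H^s$ bound. By compactness and Fatou's lemma, a subsequence converges to $\chi_E$, where $E$ minimizes the $\sigma$-perimeter in $\Omega_{1,\tau}$ with data $\mathcal C_\tau$.

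If $\tau=\tau_0$, then $E=\mathcal C$ by (M2). If $\tau>\tau_0$, every small translate of $\mathcal C$ is contained in $\mathcal C_\tau$ outside $\Omega_{1,\tau}$, and hence in $E$ by (M2). So $0$ is an interior point of $E$, and (M3) gives $u_j(0)\to1$. The remaining case is symmetric. ∎

Fix $R$ large. The same change of variables shows that limits of minimizers, as $\tau$ varies, are minimizers. So the set of $\tau\in[\tau_0/2,2\tau_0]$ admitting a minimizer with $u(0)\le0$ is closed, as is the set admitting one with $u(0)\ge0$. These sets cover the interval and are nonempty by Lemma 6. Hence they intersect.

Along a sequence $R_j\to\infty$ we thus obtain $\tau_j$ and, suppressing the index $j$,
$$u_1\le u_2\ \text{ in }\mathcal S(R_j,\tau_j),\qquad u_1(0)\le0\le u_2(0).$$
Write $\Omega=\Omega_{R_j,\tau_j}$ and
$$\rho_j=\max_{i=1,2}\operatorname{dist}(0,\{u_i=0\}).$$
Lemma 6 gives $\tau_j\to\tau_0$ and $\rho_j/R_j\to0$.

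**Proposition 7.** The sequence $\rho_j$ is bounded.

To prove this, we assume until the end of its proof in Section 6 that $\rho_j\to\infty$.

**Lemma 8.** Let $r_j/\rho_j\to\infty$, $v_i=u_i(r_j\,\cdot)$ and $w=v_2-v_1$. Then $v_i\to\chi_{\mathcal C}$ in $L^1_{\rm loc}$ and locally uniformly off $\partial\mathcal C$. On each compact set disjoint from $\partial\mathcal C$, for large $j$,
$$w\le Cr_j^{-\sigma}\|w\|,\qquad\text{where }\ \|w\|=\int\frac{w(y)\,dy}{(1+|y|)^{n+\sigma}}.\tag{6}$$
The constant depends only on the compact set, $n$ and $\sigma$.

*Proof.* Pass to subsequences. If $r_j/R_j\to0$, then by (M3) each limit is $\chi_E$ with $E\in\mathcal M$ and $0\in\partial E$. So $E=\mathcal C$. Otherwise, use Lemma 6(ii) and $\tau_j\to\tau_0$.

Near a point of $\mathcal C$, double monotonicity bounds $v_i$ from below by its average over a fixed open subset of $\mathcal C$. This gives uniform convergence there. The other phase is symmetric.

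Let $B$ be a ball with $\overline{4B}\cap\partial\mathcal C=\emptyset$. The function $w\ge0$ is continuous and vanishes outside $\Omega/r_j$. Since $f'(\pm1)=-2$, for large $j$ we have
$$Lw+r_j^\sigma w\le0\quad\text{in }4B\cap(\Omega/r_j).$$
So $w$ lies below its $L$-harmonic replacement in $aB$, for $3\le a\le4$. Averaging the Poisson formula in $a$ gives $w\le C\|w\|$ in $2B$.

Let $\eta$ be a cutoff supported in $B$. At a positive maximum point $x$ of $\eta w$,
$$0\le L(\eta w)=\eta Lw+\int(\eta(x)-\eta(y))w(y)K(x-y)\,dy\le-r_j^\sigma\eta w+C\|w\|.$$
This proves (6). ∎

## 5. The gap between the two minimizers decays fast

### 5.1. A family of displacements

Let $e=(e_1,e_2)$ be the unit vector of the ray that represents $\partial\mathcal C$ in the quadrant. The inner normal is $\nu=(e_2,-e_1)$. Let $\theta(z)$ be the angle between $z$ and $e$. Define
$$\Phi(z,t)=t(1-t)\left(\frac{te_1+(1-t)e_2}{tz_1+(1-t)z_2}\right)^{\alpha}.$$
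On the ray, $\Phi=t(1-t)|z|^{-\alpha}$. We can therefore fix a narrow sector $S=\{\theta\le\omega\}$ in the open quadrant, and a compact interval $I$ containing $[0,1]$ in its interior, such that $\Phi_{tt}<0$ on $S\times I$. Put
$$\xi=(A,-B),\qquad A=\Phi-t\Phi_t,\qquad B=\Phi+(1-t)\Phi_t.$$
The field $\xi$ is homogeneous of degree $-\alpha$ in $z$ and has three properties.

**(D1)** We have $A,B\ge0$ and $A+B>0$. Moreover, $\xi(z,t)\succeq\xi(z,0)$ for $t<0$, and $\xi(z,t)\succeq\xi(z,1)$ for $t>1$.

This follows from $A|_{t=0}=B|_{t=1}=0$, $A_t=-t\Phi_{tt}$ and $B_t=(1-t)\Phi_{tt}$.

**(D2)** With $t_*=e_1/(e_1+e_2)$ and $c_0=e_1e_2/(e_1+e_2)$,
$$\xi(re,t)\cdot\nu=r^{-\alpha}\big(c_0+(e_1+e_2)(t-t_*)^2\big).$$

Indeed, on the ray $A=t^2r^{-\alpha}$ and $B=(1-t)^2r^{-\alpha}$.

**(D3)** There is a smooth vector $\mathbf m(z,t)$ such that $D_z\xi+\xi_t\otimes\mathbf m$ is antisymmetric.

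To see this, use the orthogonal vectors $\mathbf p=(1-t,-t)$ and $\mathbf q=(t,1-t)$. We have $\xi\cdot\mathbf p=\Phi$, and $\Phi$ depends on $z$ only through $\mathbf q\cdot z$. Hence $\mathbf p\cdot(D_z\xi)\mathbf p=0$. Since $\xi_t=-\Phi_{tt}\mathbf q\ne0$, a unique choice of $\mathbf m$ cancels the other two entries of the symmetric part.

### 5.2. Deformations adapted to a contact point

Put $N_\Lambda=\{\theta\le\omega/2,\ 1/\Lambda\le|z|\le\Lambda\}$. Fix unit vectors $\epsilon_1\in\mathbb R^p$ and $\epsilon_2\in\mathbb R^q$.

**Lemma 9.** There is $c_1>0$ such that for each $\Lambda\ge2$ there is $\omega'\in(0,\omega/8)$ with the following property. Let $|z|=1$, $\theta(z)\le2\omega'$, $t\in[0,1]$, and $x=(z_1\epsilon_1,z_2\epsilon_2)$. Then there are a planar field $X\succeq0$ and a family $\Xi_\delta$ as in Section 3, both depending smoothly on $(z,t)$, such that:

(i) $\overline{\Xi_\delta y}=\bar y+\delta X(\bar y)$ and $X(z)=\xi(z,t)$. On $N_\Lambda$ we have $X=\xi(\cdot,T(\cdot))$ for a function $T$ with values in $I$.

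(ii) $|K_\delta(x,y)-K_{-\delta}(x,y)|\le C|\delta|\min(1,|x-y|)K(x-y)$, uniformly in $(z,t)$.

(iii) The kernel $\dot K=\partial_\delta K_\delta(x,\cdot)|_{\delta=0}$ satisfies $\int\dot K=0$ and $\int\chi_{\mathcal C}\dot K\ge c_1$.

*Proof.* All cutoffs take values in $[0,1]$. Let $\vartheta$ be a cutoff supported in the unit disc and equal to $1$ near $0$. Let $\eta$ be a cutoff compactly supported in the interior of $S$ and equal to $1$ on $N_\Lambda$. For a small $\varrho>0$, set
$$T(z')=t_*+\vartheta\Big(\frac{z'-z}{\varrho}\Big)\big(t-t_*+\mathbf m(z,t)\cdot(z'-z)\big),\qquad X=\eta\,\xi(\cdot,T).$$
Then $T\in I$, and $DX(z)$ is antisymmetric by (D3).

Let $D^i_a$ be the conformal dilation of the unit sphere that fixes $\pm\epsilon_i$ and has differential $a\,\mathrm{Id}$ at $\epsilon_i$. Write $y=(\bar y_1\upsilon_1,\bar y_2\upsilon_2)$ with $|\upsilon_i|=1$. Define the $i$-th block of $\Xi_\delta y$ to be
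$$\big(\bar y_i+\delta X_i(\bar y)\big)\,D^i_{a_i}(\upsilon_i),\qquad a_i=\frac{\bar y_i}{\bar y_i+\delta X_i(\bar y)}.$$
For small $|\delta|$ this is a diffeomorphism, and (i) holds.

The matrix $M_\delta=D\Xi_\delta(x)$ equals $\mathrm{Id}+\delta DX(z)$ on the plane spanned by $\epsilon_1,\epsilon_2$. On the orthogonal complement it is the identity. By antisymmetry, $M_\delta^TM_\delta$ is even in $\delta$, and so is $\det M_\delta\,K(M_\delta(y-x))$. The difference between this kernel and $K_\delta$ has $\delta$-derivative $O(\min(1,|x-y|)K)$. This proves (ii).

We have $\dot K=\operatorname{div}_y\big[(Z(y)-Z(x))K(y-x)\big]$. Since $DZ(x)$ is antisymmetric, the flux through a small sphere of radius $\varepsilon$ about $x$ is $O(\varepsilon^{1-\sigma})$. The flux at infinity vanishes. Thus $\int\dot K=0$.

Now let $z=e$. By (3) and (D2),
$$\int\chi_{\mathcal C}\dot K=-2J(\eta c_0r^{-\alpha}+\beta)(x),\qquad \beta=(e_1+e_2)r^{-\alpha}(T-t_*)^2.$$
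Define $c_1>0$ by $J(c_0r^{-\alpha})(x)=-2c_1$, using Lemma 4(i). Inserting $\eta$ only decreases this value.

The function $\beta$ vanishes for $|\log r|\ge2\varrho$. It lies below the function obtained by deleting $\vartheta$, which is uniformly smooth near $r=1$ and agrees with $\beta$ there. Splitting the integral (4) at $|\ell'|=2\varrho$ gives
$$J\beta(x)\le C\varrho^{1-\sigma}+(C-c\varrho^{-1-\sigma})\beta(1).$$
Fix $\varrho$, independently of $t$ and $\Lambda$, so that this is at most $c_1$. Then $\int\chi_{\mathcal C}\dot K\ge2c_1$ when $z=e$. The integral is continuous in $(z,t)$, by (ii) and dominated convergence. This gives $\omega'$. ∎

### 5.3. The sliding argument

Let $\psi$ be smooth on $S$ and homogeneous of degree $-1-\alpha-\sigma$. On the unit circle we require
$$\psi\ge c_1/2,\qquad \psi=c_1/2\ \text{ for }\theta\le\omega',\qquad \psi=M\ \text{ for }\theta\ge2\omega'.$$
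The constants $\Lambda$ (and hence $\omega'$) and $M$ are fixed in Step 2 below, independently of $j$.

Fix $\delta_0>0$ so small that, for unit vectors $z\in S$, $\delta_0|\xi|$ is much smaller than the distance from $z$ to the axes. For $0<\lambda\le\delta_0r^{1+\alpha}$, say that $P(r,\lambda)$ holds if, whenever $|z|=r$,
$$u_2(z-\lambda\xi(z,t))-u_1(z+\lambda\xi(z,t))\le\lambda\psi(z)\qquad(z\in S,\ 0\le t\le1),\tag{7}$$
$$u_2(z)-u_1(z)\le\lambda r^{-1-\alpha}\qquad(z\notin S).\tag{8}$$
By (D1) and double monotonicity, these inequalities persist when $\lambda$ increases, and (7) extends to all $t\in I$. Double monotonicity also gives
$$u_2(z^-)-u_1(z^+)\le(u_2-u_1)(z')\qquad\text{whenever }z^-\preceq z'\preceq z^+.\tag{9}$$

**Proposition 10.** There are constants $C_1,C_2$ such that $P(r,C_1\rho_j^{1+\alpha})$ holds for all $r\ge C_2\rho_j$ and all large $j$.

*Proof.* **Step 1: starting the slide.** We claim that if $r_j/\rho_j\to\infty$ and $\delta\in(0,\delta_0]$ is fixed, then $P(r_j,\delta r_j^{1+\alpha})$ holds for large $j$.

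Rescale as in Lemma 8. Then $\|w\|\to0$, so $w=o(r_j^{-\sigma})$ on compact sets off the cone. This gives (8). By (D1), $\xi\cdot\nu\geq c>0$ for $|z|=1$, so one of the points $z\pm\delta\xi$ is at distance at least $c\delta$ from the ray. Applying (9) with $z'$ equal to that point gives (7).

Consequently there is $C_2$ such that, for large $j$ and all $r\ge C_2\rho_j$,
$$\lambda(r):=\inf\{\lambda:P(r,\lambda)\}\le\tfrac12\delta_0r^{1+\alpha}.$$
By (9), $\lambda(r)=0$ when $r$ is much larger than $R_j$. Put $\lambda_j=\sup_{r\ge C_2\rho_j}\lambda(r)$. It suffices to bound $\lambda_j/\rho_j^{1+\alpha}$, since we may then enlarge $C_2$. Suppose instead that this ratio tends to infinity.

For each $j$, let $r_j$ be a limit point of a maximizing sequence of radii, and put
$$\delta=\delta_j=\lambda_jr_j^{-1-\alpha}\le\delta_0/2.$$
Then $r_j/\rho_j\to\infty$. The claim, applied to nearly maximizing radii, gives $\delta\to0$. From now on we use $v_i=u_i(r_j\,\cdot)$ and $w=v_2-v_1$.

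**Step 2: an integral bound.** We claim that, for large $j$,
$$\int_{A_r}w\le C_0\,\delta\,r^{n-1-\alpha}\qquad\text{for all }r>0,\tag{10}$$
where $C_0$ does not depend on $\Lambda$ or $\psi$.

If $\delta r^{-1-\alpha}\ge\delta_0/2$, this follows from $w\le2$. Otherwise $rr_j\ge C_2\rho_j$, and (7) and (8) hold with $\lambda=2\lambda_j$. Outside $S$, use (8). In $S$, take $t=1/2$ in (7) to get
$$w(z)\le[v_2(z)-v_2(z-2\delta\xi)]+[v_1(z+2\delta\xi)-v_1(z)]+2\delta r_j^{-\sigma}\psi(z).$$
The last term is at most $\delta r^{-1-\alpha}$ for large $j$, since $rr_j\to\infty$. The brackets increase if $2\delta\xi$ is replaced by the constant vector $(d,-d)$, with $d=C\delta r^{-\alpha}$. Because $v_i$ is bounded and monotone in each variable, their integrals over this part of $A_r$ are at most $Cdr^{n-1}$. This proves (10).

As $\alpha<n-1$, summing (10) gives $\|w\|\le C\delta$. Fix $\Lambda$, depending only on $C_0$, $c_1$ and the exponents, so that (10) implies
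$$2\int_{|y|\notin[1/\Lambda,\Lambda]}w(y)K(x-y)\,dy\le c_1\delta\qquad(|x|=1).\tag{11}$$
This fixes $\omega'$. By (6), on each compact set off the cone,
$$w\le C\delta r_j^{-\sigma}.\tag{12}$$
Fix $M\ge c_1$ larger than the constant in (12) for the set $\{\theta\ge\omega',\ 1/2\le|z|\le2\}$.

**Step 3: a contact point.** For fixed $j$, take violations of $P$ along the maximizing radii, with $\lambda\uparrow\lambda_j$. By (12), they are eventually violations of (7) and not of (8).

By (9), $w$ is bounded below by a positive number at both displaced points. Since $w$ is continuous and vanishes outside $\Omega/r_j$, these points stay in a compact subset of $\Omega/r_j$. In the limit we obtain a unit vector $z\in S$, a parameter $t\in[0,1]$, and points $z^\pm=z\pm\delta\xi(z,t)$ in $\Omega/r_j$, with
$$v_2(z^-)-v_1(z^+)\ge\delta r_j^{-\sigma}\psi(z).\tag{13}$$
By (9), (12) and the choice of $M$, we have $\theta(z)\le2\omega'$.

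On the other hand, (7) holds on $r_jN_\Lambda$ with $\lambda=\lambda_j$. If both displaced points lie in $\Omega$, this follows by letting $\lambda\downarrow\lambda_j$. If not, it follows from (9). In particular, (13) is an equality.

**Step 4: comparing the equations.** Take $x$ and $\Xi_\delta$ from Lemma 9, and put
$$g=v_2\circ\Xi_{-\delta}-v_1\circ\Xi_\delta.$$
Then $g\le\delta r_j^{-\sigma}\psi$ on $N_\Lambda$, with equality at $x$. Also, $g\le w$ everywhere, by (9). Changing variables in the two integrals gives
$$Lv_2(z^-)-Lv_1(z^+)=\int(g(x)-g)\,K_{-\delta}+\int\big(v_1\circ\Xi_\delta-v_1(z^+)\big)(K_\delta-K_{-\delta}).\tag{14}$$
All these integrals converge absolutely, because $\sigma<1$.

For large $j$ we have $K_{-\delta}\le2K$. Split the first integral in (14) into three parts:

- On $N_\Lambda$ it is at least $-C\delta r_j^{-\sigma}$, because $\psi$ is Lipschitz there.
- On the rest of $\{1/\Lambda\le|y|\le\Lambda\}$ it is at least $-C\delta r_j^{-\sigma}$, by (12).
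- Outside this annulus it is at least $-c_1\delta$, by (11).

For the second integral, pass to a subsequence along which $z$, $t$ and $v_1(z^+)$ converge. We have $v_1\circ\Xi_\delta\to\chi_{\mathcal C}$ in $L^1_{\rm loc}$. By Lemma 9(ii) and dominated convergence, the integral divided by $\delta$ tends to $2\int\chi_{\mathcal C}\dot K\ge2c_1$. The limit of $v_1(z^+)$ drops out because $\int\dot K=0$.

Using the equations $Lv_i=r_j^\sigma f(v_i)$, we conclude that
$$r_j^\sigma\big[f(v_2(z^-))-f(v_1(z^+))\big]\ge(c_1-o(1))\,\delta.\tag{15}$$

If $\theta(z)\le\omega'$, then equality in (13) and $f'\le1$ bound the left side of (15) by $c_1\delta/2$. If $\theta(z)\ge\omega'$, the values $v_2(z^-)>v_1(z^+)$ are both close to $1$ or both close to $-1$, by Lemma 8. The left side is then negative. Both cases contradict (15). ∎

## 6. The minimizer in $\mathbb R^n$

*Proof of Proposition 7.* By (M3), along a subsequence $u_i(\rho_j\,\cdot)\to\chi_{E_i}$, with $E_1\subset E_2$. Each rescaled function has a zero in $\overline{B_1}$, so $E_i\in\mathcal M$. The inequalities $u_1(0)\le0\le u_2(0)$ show that $0$ is an interior point of neither $E_1$ nor $E_2^c$.

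By Lemma 5(ii), either $E_1\subset\mathcal C$ or $E_1\supset\mathcal C$. In the second case $0\in\partial E_1$, so $E_1=\mathcal C$. Arguing in the same way for $E_2$, we get
$$E_1\subset\mathcal C\subset E_2.$$

The graph functions thus satisfy $h_1\le0\le h_2$. We claim that $h_2-h_1=O(r^{-\alpha})$. Otherwise, since the graphs have small slope, there are arbitrarily distant points $z\in S$ for which both points $z\pm C_1\xi(z,1/2)$ lie strictly between them. Apply (7) at $\rho_jz$ with $\lambda=C_1\rho_j^{1+\alpha}$. Its left side tends to $2$ and its right side to $0$, contradicting Proposition 10.

Lemma 5(i) now gives $E_1=E_2=\mathcal C$. But by the definition of $\rho_j$, one of the functions $u_i$ has constant sign in $B_{\rho_j}$. So one of the sets $E_i$ contains $B_1$ or is disjoint from it. This is a contradiction. ∎

A subsequence of $u_1$ therefore converges locally uniformly to a doubly monotone global minimizer $v$ that has a zero. By (M3), every blow-down of $v$ is $\chi_E$ with $E\in\mathcal M$ and $0\in\partial E$. Hence $E=\mathcal C$, and $v$ is not one-dimensional. The strong maximum principle gives $|v|<1$. This proves the first part of Theorem 2.

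## 7. The monotone solution in $\mathbb R^{n+1}$

We return to the normalization (1), and write $(x,t)\in\mathbb R^n\times\mathbb R$. Let $w_0$ be the increasing solution on $\mathbb R$ with limits $\pm1$. It exists and is unique up to translation, and $w_0'>0$ [CS]. We use the following form of the sliding method [BN].

**Lemma 11.** Let $U\subset B_R\times\mathbb R$ be open. Let $u,\tilde u:\mathbb R^{n+1}\to[-1,1]$ be continuous and tend uniformly to $\pm1$ as $t\to\pm\infty$. Put $\tilde u_h=\tilde u(x,t+h)$. Suppose that, for every $h>0$, both $u$ and $\tilde u_h$ solve (1) in $U$, and $u<\tilde u_h$ outside $U$. Then $u\le\tilde u_h$ for all $h\ge0$.

*Proof.* A positive maximum of $u-\tilde u_h$ is attained in $U$, and there $f(u)>f(\tilde u_h)$. This forces $u>-1/\sqrt3$ and $\tilde u_h<1/\sqrt3$. Hence $-T\le t\le T-h$ at that point, for some $T$ independent of $h$. So $u\le\tilde u_h$ for $h>2T$.

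Suppose that the inequality fails for some $h>0$, and let $h_*$ be the supremum of such $h$. The maximum points accumulate at a point where $u$ touches $\tilde u_{h_*}$ from below. This point lies in $U$, which contradicts the strong maximum principle. ∎

Fix $R$. For $a\ge0$ put
$$g_a(x,t)=\frac{1+v(x)}2\,w_0(t+a)+\frac{1-v(x)}2\,w_0(t-a).$$
This function is strictly increasing in $t$ and lies between the solutions $w_0(t\mp a)$. The method of sub- and supersolutions gives a solution $u^a$ in $B_R\times\mathbb R$, with exterior data $g_a$, between the same two functions. It is continuous, because the standard barrier gives $|u^a-g_a|\le C(R^2-|x|^2)_+^s$.

By Lemma 11, $u^a$ is unique and nondecreasing in $t$. So it depends continuously on $a$, and $\partial_tu^a>0$ in the cylinder by the strong maximum principle.

Moreover, $u^a$ minimizes in each $U=B_R\times(-T,T)$. Indeed, a minimizer in $U$ with data $u^a$ is at most $u^a$ by Lemma 11. It is at least $u^a$ by the same lemma after the substitution $(t,u)\mapsto(-t,-u)$.

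Define $t_a$ by $u^a(0,t_a)=v(0)$, and put $\gamma(a)=\partial_tu^a(0,t_a)$. The function $\gamma$ is continuous. Since $u^0=w_0(t)$,
$$\gamma(0)=\gamma_1:=w_0'\big(w_0^{-1}(v(0))\big)>0,$$
and $\gamma_1$ does not depend on $R$.

We claim that $\gamma(a)\to0$ as $a\to\infty$. A subsequential limit $u^\infty$ of $u^a$ is nondecreasing in $t$ and minimizes in the cylinder with data $v(x)$. Its limits $v^\pm(x)$ as $t\to\pm\infty$ also minimize in the cylinder. Test their minimality inequality (2) with $\phi_T=\phi(x)1_{(-T,T)}(t)$. By the Fourier transform and the subadditivity of $\lambda\mapsto\lambda^s$,
$$\langle(-\Delta)^s\phi_T,\phi_T\rangle\le2T\langle(-\Delta)^s\phi,\phi\rangle+O(T^{1-\sigma}).$$
Dividing by $2T$ and letting $T\to\infty$ shows that $v^\pm$ minimize in $B_R\subset\mathbb R^n$. By (M2), $v^\pm=v$, and so $u^\infty=v$.

Thus $u^a(0,\pm1)\to v(0)$. The monotone function $u^a(0,\cdot)$ therefore has oscillation $o(1)$ on the smallest interval containing $-1$, $1$ and $t_a$. Its second derivative is uniformly bounded, so $\gamma(a)\to0$, as claimed.

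For each $R$, choose $a$ with $\gamma(a)=\gamma_1/2$, and translate so that $t_a=0$. Letting $R\to\infty$ along a subsequence gives a global minimizer $u$ in $\mathbb R^{n+1}$ that is $G$-invariant in $x$ and satisfies
$$\partial_tu\ge0,\qquad u(0)=v(0),\qquad \partial_tu(0)=\gamma_1/2.$$
The strong maximum principle gives $\partial_tu>0$.

Suppose that $u$ is one-dimensional. By symmetry, $\nabla u(0)$ points in the $t$ direction, so $u$ depends only on $t$. Its limits at $\pm\infty$ are distinct constant global minimizers, and so equal $\pm1$ by (M3). Then $u$ is a translate of $w_0$, which forces $\partial_tu(0)=\gamma_1$. This contradiction proves Theorem 2, and with it Theorem 1. ∎
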